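\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\def\F{{\bf F}}
\def\n{\noindent}
\def\Inv{{\rm Inv}}
\def\Sym{{\rm Sym}}
\def\Ch{{\rm Ch}}
\def\la{\langle}
\def\ra{\rangle}
\def\cO{\mathcal{O}}
\def\cL{\mathcal{L}}

\begin{document}

\begin{center}
A chain lemma for sums of symbols,\\ and the cohomological invariants of extraspecial groups
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

Let $p$ be a prime and let $k_0$ be a field of characteristic $\neq p$ containing a primitive $p$-th root of unity $\zeta$. For an extension $K$ of $k_0$, put $H^\bullet(K)=\bigoplus_{n\geqslant 0}H^n(K,\F_p)$, and write $(a)\in H^1(K)$ for the class of $a\in K^\times$. A {\it relation} of length $m$ over $K$ is a tuple $z=(a_1,b_1,\dots,a_m,b_m)$ of elements of $K^\times/K^{\times p}$ such that
$$(a_1)(b_1)+\cdots+(a_m)(b_m)=0\quad\text{in }H^2(K).$$
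This means that the tensor product of the $m$ symbol algebras $(a_i,b_i)_\zeta$ is a matrix algebra. It also means that the $({\bf Z}/p)^{2m}$-torsor defined by $z$ lifts to the extraspecial Heisenberg group $G_m$ of order $p^{2m+1}$.

When $m=1$, the condition says that $b_1$ is a norm from $K(a_1^{1/p})$. In general, the Merkurjev--Suslin theorem [MS] shows that every relation follows from Steinberg relations, but it gives no bound for the number of steps or for the number of auxiliary symbols. We show that, up to an extension of degree prime to $p$, no auxiliary symbol is needed, and we find the order of magnitude of the number of steps. We then obtain for $G_m$ a splitting principle and an explicit basis of invariants, of the kind given by Serre for Weyl groups in [S2].

\smallskip

Let $V$ be the symplectic $\F_p$-vector space with basis $e_1,f_1,\dots,e_m,f_m$, where $\la e_i,f_i\ra=1$ and the planes $\F_pe_i\oplus\F_pf_i$ are mutually orthogonal. For a tuple $z$ and a vector $v=\sum(\alpha_ie_i+\beta_if_i)$, put
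$$z(v)=\prod_i(-1)^{\alpha_i\beta_i}a_i^{\alpha_i}b_i^{\beta_i}\ \in K^\times/K^{\times p}.$$
Let $v\neq0$, and let $N\in K^\times$ be a norm from the \'etale algebra $K[T]/(T^p-z(v))$. The {\it move} along $v$ with factor $N$ is the substitution
$$a_i\mapsto a_iN^{\beta_i},\qquad b_i\mapsto b_iN^{-\alpha_i}\qquad(1\leqslant i\leqslant m).$$
It replaces the function $z(u)$ by $z(u)N^{\la u,v\ra}$. For any $N\in K^\times$, bilinearity and the formula $\{N,N\}=\{-1,N\}$ give
\begin{equation}
\sum\{a_iN^{\beta_i},b_iN^{-\alpha_i}\}=\sum\{a_i,b_i\}-\{z(v),N\}\quad\text{in }K_2(K)/p.
\end{equation}
Hence a move does not change $\sum\{a_i,b_i\}$.

\medskip

\n {\bf Theorem A.}

(i) {\it Let $z$ be a relation of length $m$ over $K$. Over a suitable finite extension of $K$ of degree prime to $p$, it can be transformed into $(1,\dots,1)$ by at most $p^m+m$ moves.}

(ii) {\it There are relations of length $m$ which need at least $(p^m-1)/(p-1)$ moves, over every such extension.}

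\smallskip

\n [Thus, for $p=2$, the optimal number of moves lies between $2^m-1$ and $2^m+m$.]

\medskip

The proof of (i) uses only Chern classes on towers of projective bundles and Dickson's description of the invariants of ${\rm GL}_m(\F_p)$. In particular it does not use [MS]. Since $K_2(K)/p$ injects into $K_2(K')/p$ when $[K':K]$ is prime to $p$, it gives at once a new proof that the norm residue map $K_2(K)/p\to H^2(K)$ is injective.

It also gives a bound for Pfister numbers. By [BRV], \S4, these grow at least exponentially, and that paper notes the lack of an explicit upper bound.

\medskip

\n {\bf Corollary.} {\it Let $q$ be a quadratic form of dimension $2m+2\geqslant4$ over a field of characteristic $\neq2$, with trivial discriminant and trivial Clifford invariant. After an extension of odd degree, $q$ is Witt equivalent to a sum of at most $(m-1)(2^m+m)$ forms similar to $3$-fold Pfister forms.}

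\medskip

We now turn to invariants. {\it For these we assume that $-1$ is a $p$-th power in $k_0$}, which is automatic when $p$ is odd. Then $u\mapsto z(u)$ is a homomorphism, and $(t)(t)=0$ for every $t$.

Let $R_m(K)$ be the set of relations of length $m$ over $K$. Let $I_m$ be the $H^\bullet(k_0)$-algebra of morphisms of functors $R_m\to H^\bullet$. It is a subalgebra of $\Inv(G_m)$, the algebra of cohomological invariants mod $p$ of $G_m$, cf. [S1], \S4.

For $J\subset[1,2m]$, let $w_J\in I_m$ be the product of those terms of the sequence $(a_1),(b_1),\dots,(a_m),(b_m)$ whose positions belong to $J$. Say that $J$ is {\it admissible} if $|J\cap[1,2j]|\leqslant j$ for $j=1,\dots,m$. By induction on $m$, there are $\binom{2m}{d}-\binom{2m}{d-2}$ admissible sets of size $d$, for $0\leqslant d\leqslant m$.

\medskip

\n {\bf Theorem B.}

(i) {\it An element of $\Inv(G_m)$ whose restriction to every abelian subgroup is $0$ is itself $0$.}

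(ii) {\it If $p$ is odd, the $w_J$ with $J$ admissible form an $H^\bullet(k_0)$-basis of $I_m$. In particular $I_m$ is free of rank $\binom{2m+1}{m}$.}

(iii) {\it If $p$ is odd and $p>1+m/2$, one gets a basis of $\Inv(G_m)$ by adding to these $w_J$ a family of $\binom{2m}{m}-\binom{2m}{m-2}$ invariants of degree $m+1$.}

\medskip

\n {\it Examples.} 1. For $p$ odd, the numbers of basis elements of $\Inv(G_m)$ in degrees $0,1,\dots,m+1$ are $1,2,2$ for $m=1$; they are $1,4,5,5$ for $m=2$, and $1,6,14,14,14$ for $m=3$.\\
2. If $k_0$ is algebraically closed, (i) shows that $G_m$ has no nonzero invariant of degree $>m+1$, for every $p$. Its essential dimension is $p^m$, cf. [KM].

\bigskip

\n {\bf Frames.}

\smallskip

Let $A$ be a central simple $K$-algebra of degree $p^m$. A {\it frame} of $A$ is a decomposition $A=\bigoplus_{u\in V}L_u$ into lines spanned by invertible elements, with
$$L_uL_w=L_{u+w},\qquad XY=\zeta^{\la u,w\ra}YX\quad(X\in L_u,\ Y\in L_w).$$
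Then $L_0=K$. Let $z(u)$ be the class of $X^p$ in $K^\times/K^{\times p}$, for any nonzero $X\in L_u$. This is the function attached above to the tuple $(z(e_1),z(f_1),\dots)$. Conversely, every tuple comes from the obvious frame of $\bigotimes(a_i,b_i)_\zeta$.

Moves can be carried out inside $A$. Let $v\neq0$ and put $E_v=\bigoplus_{j\in\F_p}L_{jv}$, which is isomorphic to $K[T]/(T^p-z(v))$. Let $\sigma$ be the automorphism of $E_v$ which is $\zeta^j$ on $L_{jv}$. For $x\in E_v^\times$ with norm $N$, and $k\geqslant0$, put
$$x^{[k]}=x\,\sigma(x)\cdots\sigma^{k-1}(x),$$
so that $x^{[k+p]}=Nx^{[k]}$. Let $k(u)\in\{0,\dots,p-1\}$ represent $\la u,v\ra$, and put
\begin{equation}
L'_u=x^{[k(u)]}L_u.
\end{equation}
A nonzero $X\in L_u$ acts on $E_v$ by conjugation as $\sigma^{k(u)}$. Hence, for $Y\in L_w$,
$$(x^{[k(u)]}X)(x^{[k(w)]}Y)=x^{[k(u)+k(w)]}XY,\qquad (x^{[k(u)]}X)^p=N^{k(u)}X^p.$$
Moreover $\bigoplus_jL'_{u+jv}=E_vL_u$. So $(L'_u)$ is a frame of $A$, and its tuple is obtained from $z$ by the move along $v$ with factor $N$.

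\bigskip

\n {\bf Divided differences.}

\smallskip

Assume $m\geqslant1$, and put $\ell=p^m-p^{m-1}$. For $v\neq0$, the transvection $t_v:u\mapsto u+\la u,v\ra v$ acts on the polynomial ring $\Sym(V)$. The operator
$$\partial_vg=(t_vg-g)/v$$
lowers degrees by $1$. Fix a Lagrangian subspace $B$ of $V$, and let $\delta\in\Sym(V)$ be the component of degree $\ell$ of $\prod_{u\in B}(1+u)$.

Recall Dickson's theorem [Di]: if $\dim W=m$, the ring $\Sym(W)^{{\rm GL}(W)}$ is a polynomial ring on the components of $\prod_{u\in W}(1+u)$ of degrees $p^m-p^i$, $0\leqslant i<m$. In particular $\delta\neq0$, and ${\rm GL}(W)$ has no nonzero invariant of degree $d$ with $0<d<\ell$.

\medskip

\n {\bf Lemma 1.} {\it There are nonzero vectors $v_1,\dots,v_\ell$ such that the constant $\partial_{v_1}\cdots\partial_{v_\ell}\delta$ is not $0$.}

\smallskip

\n {\it Proof.} For a Lagrangian $E$, let $g_E$ be the image of $g\in\Sym(V)$ in $\Sym(V/E)$. Let $\mathfrak n$ be the ideal of those $g$ with $g_E=0$ for every $E$; it is stable under ${\rm Sp}(V)$.

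Suppose that $g\notin\mathfrak n$ is homogeneous of degree $d>0$, and that $\partial_vg\in\mathfrak n$ for every $v$. The $t_v$ generate ${\rm Sp}(V)$, so $g$ is invariant modulo $\mathfrak n$. The group ${\rm Sp}(V)$ is transitive on the Lagrangians, and the stabilizer of $E$ maps onto ${\rm GL}(V/E)$. Hence, for every $E$, the polynomial $g_E$ is a nonzero invariant of ${\rm GL}(V/E)$. This forces $d\geqslant\ell$. It also excludes $g=\delta$, since $\delta_B=0$.

Now $\delta\notin\mathfrak n$, because $\delta_E\neq0$ when $E$ is a complement of $B$. By what precedes, we can choose $v_\ell$ with $\partial_{v_\ell}\delta\notin\mathfrak n$, then $v_{\ell-1}$ with $\partial_{v_{\ell-1}}\partial_{v_\ell}\delta\notin\mathfrak n$, and so on down to degree $0$. \hfill$\square$

\medskip

For a smooth projective $K$-variety $Z$, let $\Ch(Z)$ be its Chow ring mod $p$. Say that $\alpha\in\Ch(Z)$ is {\it numerically trivial} if $\deg(\alpha\gamma)=0$ in $\F_p$ for every $\gamma\in\Ch(Z)$. Such classes form an ideal.

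Let $(\Lambda_u)_{u\in V}$ be line bundles on $Z$ such that $y_u=c_1(\Lambda_u)\in\Ch^1(Z)$ depends linearly on $u$. Every $g\in\Sym(V)$ then defines a class $g(y)\in\Ch(Z)$. Given $v\neq0$, let $\pi:Z'\to Z$ be the bundle of lines in $\bigoplus_{j=0}^{p-1}\Lambda_v^{\otimes j}$, and put
\begin{equation}
\Lambda'_u=\cO(-1)^{\otimes k(u)}\otimes\pi^*\Lambda_u.
\end{equation}
With $h=c_1(\cO(-1))$, we have $y'_u=y_u+\la u,v\ra h$, which is again linear in $u$.

\medskip

\n {\bf Lemma 2.} {\it If $g(y')$ is numerically trivial on $Z'$, then $(\partial_vg)(y)$ is numerically trivial on $Z$.}

\smallskip

\n {\it Proof.} Substitute $u+\la u,v\ra T$ for $u$ in $g$, and reduce modulo $T^p-v^{p-1}T$. This gives a polynomial $\sum_{k=0}^{p-1}g_kT^k$ with $g_k\in\Sym(V)$. Taking $T=0$ and $T=v$, we find $g=g_0$ and $t_vg=\sum g_kv^k$. Hence $\partial_vg=\sum_{k\geqslant1}g_kv^{k-1}$, and it is enough to show that every $g_k(y)$ is numerically trivial.

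The projective bundle formula gives $\prod_{j\in\F_p}(h-jy_v)=0$, i.e., $h^p=y_v^{p-1}h$. Hence $g(y')=\sum g_k(y)h^k$. We have $\pi_*(h^j)=0$ for $j<p-1$, and $\pi_*(h^{p-1})=\pm1$. Therefore $\pi_*(h^{p-1-k}g(y'))$ is equal to $\pm g_k(y)$ modulo the ideal generated by the $g_j(y)$, $j>k$. This class is numerically trivial, by the projection formula. We conclude by descending induction on $k$. \hfill$\square$

\bigskip

\n {\it Proof of part} (i) {\it of Theorem A.}

\smallskip

A chain of moves involves only finitely many elements. We may thus replace $K$ by the fixed field of a Sylow $p$-subgroup of the absolute Galois group of its perfect closure. Every finite extension of $K$ now has $p$-power degree. Call a tuple $z$ {\it degenerate} if $z(v)=1$ for some $v\neq0$.

\smallskip

{\it Step 1. A relation of length $m\geqslant1$ can be made degenerate by at most $\ell$ moves.}

\smallskip

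Suppose not. The relation comes from a frame of $A={\rm End}(S)$, where $S$ is a $K$-vector space of dimension $p^m$. Let $v_1,\dots,v_\ell$ be as in Lemma 1. Start from $Z_0={\rm Spec}\,K$ with $\Lambda_u=L_u$, and apply (3) successively with $v=v_1,\dots,v_\ell$. We get a tower of projective bundles
$$Z_\ell\to\cdots\to Z_1\to Z_0.$$

We define inductively open sets $U_j\subset Z_j$, and line subbundles $\cL_u\simeq\Lambda_u|_{U_j}$ of $A\otimes\cO_{U_j}$ which form a frame at each point. Take $U_0=Z_0$. Given $U_j$, put $v=v_{j+1}$. Over $U_j$, multiplication identifies $\bigoplus_i\Lambda_v^{\otimes i}$ with the bundle of algebras $\bigoplus_i\cL_{iv}$. A point of $Z_{j+1}$ above $U_j$ is thus a line in the algebra $E_v$ of the corresponding frame. Let $U_{j+1}$ be the open set where this line is spanned by an invertible element $x$, and define the new frame by (2). Since $x^{[k]}$ is homogeneous of degree $k$ in $x$, the new line bundles are those of (3).

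We claim that every $K$-point of $Z_j$ lies in $U_j$, and that its frame is obtained from the original one by $j$ moves. Indeed, if this holds for some $j<\ell$, the frame at a $K$-point of $Z_j$ is nondegenerate by assumption. Its algebra $E_v$ is then a field, so every $K$-line of $E_v$ is spanned by an invertible element.

Now consider, on $U_\ell$, the bundle of commutative algebras $\mathcal M=\bigoplus_{u\in B}\cL_u$. Choose $s\neq0$ in $S$, and consider the map
$$\mathcal M\to S\otimes\cO_{U_\ell},\qquad x\mapsto xs,$$
between vector bundles of rank $p^m$. At a $K$-point the frame is nondegenerate, so $z:B\to K^\times/K^{\times p}$ is an injective homomorphism. By Kummer theory the fiber of $\mathcal M$ is then a field, and the map is bijective at that point.

Hence $\bigoplus_{u\in B}\Lambda_u$ is trivial on an open subset of $Z_\ell$ whose complement $Y$ has no $K$-point. Its $\ell$-th Chern class, which is $\delta(y)$, therefore comes from $Y$. All the closed points of $Y$ have degree divisible by $p$, so $\delta(y)$ is numerically trivial on $Z_\ell$.

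By Lemma 2, applied $\ell$ times, the constant $\partial_{v_1}\cdots\partial_{v_\ell}\delta$ is numerically trivial on ${\rm Spec}\,K$, i.e., is $0$. This contradicts Lemma 1.

\smallskip

{\it Step 2. After at most $p^m-1+m$ moves, $z$ is equal to $1$ on some symplectic basis of $V$.}

\smallskip

Use induction on $m$, the case $m=0$ being clear. After at most $\ell$ moves, we have $z(v)=1$ for some $v\neq0$. Choose $v'$ with $\la v',v\ra=1$. Every element of $K^\times$ is a norm from $K[T]/(T^p-1)$, so one more move along $v$ gives $z(v')=1$.

Let $V'$ be the orthogonal of $\{v,v'\}$. The algebra $A$ is the tensor product of $(1,1)_\zeta$ and $\bigoplus_{u\in V'}L_u$. Hence the restriction of $z$ to $V'$ is a relation of length $m-1$. Moves along vectors of $V'$ do not change $z(v)$ and $z(v')$. The total number of moves is at most $\ell+1+(p^{m-1}+m-2)=p^m-1+m$.

\smallskip

{\it Step 3.} If $p$ is odd, $z$ is a homomorphism, so we have reached $(1,\dots,1)$.

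If $p=2$, we have reached $z(u)=(-1)^{Q'(u)}$, whereas $(1,\dots,1)$ corresponds to $(-1)^{Q(u)}$. Here $Q$ and $Q'$ are quadratic forms on $V$, with polar form $\la\ ,\ \ra$ and Arf invariant $0$. Write $Q'(u)=Q(u)+\la u,w\ra$. The equality of the Arf invariants gives $Q(w)=0$, hence $Q'(w)=0$ and $z(w)=1$. If $w\neq0$, a last move along $w$ with factor $-1$ finishes the proof. \hfill$\square$

\medskip

\n {\it Proof of part} (ii) {\it of Theorem A.}

\smallskip

Take the $a_i,b_i$ to be indeterminates, and put $F=k_0(a_1,\dots,b_m)$. The algebra $D=\bigotimes(a_i,b_i)_\zeta$ is a division algebra over $F$. Let $K$ be the function field of its Severi--Brauer variety; our tuple is a relation over $K$. By [KM], th.~2.1, the canonical $p$-dimension of $D$ is $p^m-1$. That is, if $[K':K]$ is finite and prime to $p$, every subextension of $K'/F$ which splits $D$ has transcendence degree $p^m-1$ over $F$.

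Suppose that $r$ moves suffice over such a $K'$. Each uses an element $x$ of an algebra $K'[T]/(T^p-c)$, where $c$ is a monomial in the current entries. Multiplying $x$ by a scalar changes its norm by a $p$-th power, so we may assume that one of its $p$ coordinates is $1$. Adjoin to $F$ the remaining $r(p-1)$ coordinates, together with $p$-th roots in $K'$ of the final entries. By (1), the resulting field splits $D$. Hence $r(p-1)\geqslant p^m-1$. \hfill$\square$

\medskip

\n {\it Proof of the Corollary.}

\smallskip

Write $q=\la c_1,\dots,c_{2m+2}\ra$. Take for $V$ the space of even subsets $J$ of $[1,2m+2]$, modulo complementation, with the form $|J\cap J'|\bmod2$. The even Clifford algebra of $q$ is $A\times A$ with $A$ split. The products of the Clifford generators give a frame of $A$, for which $z(J)$ is the signed discriminant of the subform $q_J=\la c_j\ra_{j\in J}$. The function $z$ determines $q$ up to similarity.

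For the form $\la1,-1,\dots,1,-1\ra$, we have $z=(-1)^Q$, where the quadratic form $Q$ vanishes on the Lagrangian spanned by $\{1,2\},\{3,4\},\dots$ We may therefore choose the symplectic basis of $V$ so that this form corresponds to $(1,\dots,1)$.

The move along $J$ with factor $N$ replaces $q_J$ by $Nq_J$. It subtracts $\la1,-N\ra\otimes q_J$ from the Witt class of $q$. By repeated use of $\la a,b,c\ra=\la a,b,c,abc\ra-\la abc\ra$, write $q_J$ in the Witt ring as a sum of $|J|/2-1\leqslant m-1$ forms similar to $2$-fold Pfister forms, and of one form similar to $\la1,-z(J)\ra$. The last one is killed by $\la1,-N\ra$, since $N$ is a norm. Each move thus costs at most $m-1$ forms similar to $3$-fold Pfister forms, and Theorem A applies. \hfill$\square$

\bigskip

\n {\bf The scalar products of an invariant.}

\smallskip

All our functors are unchanged by purely inseparable extensions, so we may assume that the ground field $k$ under consideration is perfect. The completion of $k(T)$ at a closed point of the projective line is then a power series field $\kappa((t))$, with $\kappa/k$ finite. We use the following facts, cf. [S1], \S\S7--9.

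\smallskip

(a) Every element of $H^\bullet(\kappa((t)))$ is uniquely of the form $c_0+(t)c_1$, with $c_0,c_1\in H^\bullet(\kappa)$. Its residue is $c_1$.

(b) An element of $H^\bullet(k(T))$ with no residue on the affine line is constant. For any element, the sum of the corestrictions of the residues on the projective line is $0$.

(c) Every invariant over $k$ of $d$-tuples $(t_1,\dots,t_d)$ of $p$-th power classes is uniquely of the form $\sum_{J\subset[1,d]}\prod_{j\in J}(t_j)\cdot c_J$, with $c_J\in H^\bullet(k)$.

\smallskip

\n [For $d=1$, (c) follows from (a) and (b): the value at the indeterminate $T$ has a residue only at $0$, hence is $c_0+(T)c_1$; and $T/t$ is a $p$-th power in $K((T-t))$. The general case follows by induction.]

\smallskip

Let $v_1,\dots,v_d\in V$ and $t_1,\dots,t_d\in K^\times$. For the tuple given by
\begin{equation}
z(u)=\prod_jt_j^{\la u,v_j\ra},
\end{equation}
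one finds
\begin{equation}
\sum_i(a_i)(b_i)=\sum_{j<k}\la v_j,v_k\ra(t_j)(t_k).
\end{equation}
If the $v_j$ are pairwise orthogonal, (4) is thus a relation. We call such relations {\it abelian}; they are the tuples which are trivial on some Lagrangian.

Let $a\in I_m$. By (c), its value on the abelian relation (4) has a top coefficient $c_{[1,d]}\in H^\bullet(k_0)$. By analogy with [S2], we call this coefficient a {\it scalar product}, and write it $\la a;v_1,\dots,v_d\ra$. We allow $d=0$. For instance, the invariant $z\mapsto(z(u_1))\cdots(z(u_d))$ has scalar products $\det(\la u_i,v_j\ra)$ in length $d$, and $0$ in all other lengths.

The scalar products of $a$ all vanish if and only if $a$ vanishes on the abelian relations.

\medskip

\n {\bf Lemma 3.} {\it If $a\in I_m$ vanishes on the abelian relations, then $a=0$.}

\smallskip

\n {\it Proof.} Use induction on $m$, for all ground fields at once; the case $m=0$ is clear.

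First, $a$ vanishes on the degenerate relations. Indeed, let $v\neq0$, choose $v'$ with $\la v',v\ra=1$, and let $V'$ be the orthogonal of $\{v,v'\}$. A relation with $z(v)=1$ amounts to a relation $z'$ on $V'$ together with an arbitrary class $t=z(v')$. If $z'$ is abelian, so is $z$. For fixed $t\in K^\times$, the induction hypothesis over $K$ shows that the invariant $z'\mapsto a(z)$ is $0$.

Next, $a(z)$ has residue $0$ for every relation $z$ over a field $\kappa((t))$. Write $z(u)=z_0(u)t^{\la u,v\ra}$, with $z_0$ defined over $\kappa$. By (1) and (a), $z_0$ is a relation and $z_0(v)=1$. If $v=0$, then $a(z)$ comes from $\kappa$. If $v\neq0$, then $z(v)=1$, so $z$ is degenerate and $a(z)=0$.

Finally, let $K$ be perfect, and let $z,z'\in R_m(K)$ be related by a move along $v$, with factor the norm of $x$. Let $N(T)\in K[T]$ be the norm of $1-T+Tx$, and let $z_T\in R_m(K(T))$ be obtained from $z$ by the move with factor $N(T)$. The class $a(z_T)$ has no residue, hence is constant by (b). We have $z_T=z$ over $K((T))$ and $z_T=z'$ over $K((T-1))$. Hence $a(z)=a(z')$.

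By Theorem A, it follows that $a(z)$ becomes equal to $a(1,\dots,1)=0$ over an extension of degree prime to $p$. Hence $a(z)=0$. \hfill$\square$

\medskip

\n {\it Proof of part} (i) {\it of Theorem B.}

\smallskip

The group $G_m$ is the central extension of $V^*={\rm Hom}(V,\F_p)$ by ${\bf Z}/p$ with class $\omega=\sum e_if_i\in H^2(V^*,\F_p)$. Identify $V$ with $V^*$ by $v\mapsto\la\,\cdot\,,v\ra$. Two elements of $G_m$ commute if and only if their images are orthogonal. The map $H^1(K,G_m)\to R_m(K)$ is onto. Its fibers are the orbits of $H^1(K,{\bf Z}/p)=K^\times/K^{\times p}$, acting by $\xi\mapsto t\xi$.

Let $a\in\Inv(G_m)$. By (c), there is a unique $a'\in\Inv(G_m)$ with
$$a(t\xi)=a(\xi)+(t)\,a'(\xi).$$
Computing $a(st\xi)$ in two ways, with $s$ an indeterminate, gives $a'(t\xi)=a'(\xi)$. Thus $a'\in I_m$, and we have an exact sequence
\begin{equation}
0\to I_m\to\Inv(G_m)\xrightarrow{\ a\mapsto a'\ }I_m.
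\end{equation}
A torsor lying above an abelian relation comes from an abelian subgroup of $G_m$. If $a$ vanishes on these subgroups, then $a'$ vanishes on the abelian relations, so $a'=0$ by Lemma 3. Then $a\in I_m$, and $a=0$ by Lemma 3 again. \hfill$\square$

\medskip

\n {\it Proof of part} (ii) {\it of Theorem B.}

\smallskip

Assume $p$ odd. Let $\varphi$ be a function on the $d$-tuples of pairwise orthogonal vectors of $V$, with values in an $\F_p$-vector space. Call $\varphi$ {\it additive} if it is antisymmetric, and if $v\mapsto\varphi(v,v_2,\dots,v_d)$ is additive on the orthogonal of $\{v_2,\dots,v_d\}$. Such a function is an alternating multilinear form on each isotropic subspace.

The scalar products of an element $a\in I_m$ are additive. Antisymmetry is clear. Let $v,v'$ be orthogonal to $v_2,\dots,v_d$. By (5) and the identity $(T)(1-T)=0$, the formula
$$z(u)=T^{\la u,v\ra}(1-T)^{\la u,v'\ra}\prod_{j\geqslant2}t_j^{\la u,v_j\ra}$$
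defines a relation. Let $c\in H^\bullet(k_0(T))$ be the coefficient of $(t_2)\cdots(t_d)$ in $a(z)$. It has no residue outside $0,1,\infty$. Up to a common sign, its residues at these three points are
$$\la a;v,v_2,\dots\ra,\qquad\la a;v',v_2,\dots\ra,\qquad-\la a;v+v',v_2,\dots\ra.$$
Their sum is $0$ by (b), which is the required additivity.

In view of Lemma 3, part (ii) now follows from the next lemma. In it, $w_J$ stands for the determinant function $\la w_J;v_1,\dots,v_d\ra$.

\medskip

\n {\bf Lemma 4.} {\it If $p$ is odd, every additive function of $d$ vectors is, in a unique way, a linear combination of the $w_J$ with $J$ admissible of size $d$.}

\smallskip

\n {\it Proof.} Use induction on $m$. The cases $d=0$ and $d>m$ are clear, so let $1\leqslant d\leqslant m$. Write $V=V'\perp P$, where $P$ is spanned by $e_m,f_m$. Put $x=f_m$ and $y=-e_m$. This basis of $P$ is dual to $(e_m,f_m)$, and $\la x,y\ra=1$.

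The three functions $\varphi(\dots)$, $\varphi(x,\dots)$, $\varphi(y,\dots)$ of vectors of $V'$ are additive. By induction, there is a unique combination of the admissible $w_J$ with $\{2m-1,2m\}\not\subset J$ which has the same three restrictions. Subtracting it, we may assume that they are $0$.

Then $\varphi$ vanishes on every tuple whose projection to $P$ has rank $\leqslant1$. Indeed, by linear operations, such a tuple can be put in the form $(v+\pi,v_2,\dots,v_d)$ with $v,v_j\in V'$ and $\pi\in P$, and one applies additivity to $v$ and $\pi$. This settles the case $d=1$.

Let $d\geqslant2$. By linear operations, the remaining tuples can be put in the form $(x+w,y+w',U)$. Here $U$ is a tuple of $d-2$ pairwise orthogonal vectors of $V'$, and $w,w'\in V'$ are orthogonal to $U$, with $\la w,w'\ra=-1$. Such pairs $(w,w')$ exist for every $U$, since $d\leqslant m$.

\smallskip

{\it The value $\psi(U)=\varphi(x+w,y+w',U)$ does not depend on the pair.} If only $w$ is changed, into $w_1$, the difference is $\varphi(w_1-w,y+w',U)$, which is $0$ by the rank $1$ case. The same holds if only $w'$ is changed. Now take two pairs $(w,w')$ and $(w_1,w_1')$. If $w,w_1$ are independent modulo the span of $U$, there is a $w''$ such that $(w,w'')$ and $(w_1,w'')$ are both pairs, and we are done. Otherwise, pass through a third pair whose first vector is independent of $w$ modulo that span.

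\smallskip

{\it The function $\psi$ is additive.} It is antisymmetric, and there is nothing more to prove if $d=2$. Otherwise write $U=(u,U_0)$, fix $U_0$, and let $W$ be its orthogonal in $V'$. The quotient of $W$ by its radical has dimension $\geqslant4$. For $u,u'\in W$, the equality
$$\psi(u+u')=\psi(u)+\psi(u')$$
holds as soon as some pair $(w,w')$ in $W$ is orthogonal to both $u$ and $u'$. This is the case if $\la u,u'\ra\neq0$, or if one of $u,u',u+u'$ lies in the radical of $W$.

In the remaining case, choose $u''\in W$ orthogonal to none of $u,u',u+u'$. This is possible because, $p$ being odd, $W$ is not a union of three hyperplanes. By the case already treated,
$$\psi(u+u')+\psi(u'')=\psi(u+u'+u'')=\psi(u+u'')+\psi(u')=\psi(u)+\psi(u'')+\psi(u').$$

By induction, $\psi$ is a unique combination of the $w_{J'}$ with $J'\subset[1,2m-2]$ admissible of size $d-2$. For $J=J'\cup\{2m-1,2m\}$, the function $w_J$ vanishes on the tuples whose projection to $P$ has rank $\leqslant1$, and its value on $(x+w,y+w',U)$ is $w_{J'}(U)$. Hence $\varphi$ is a unique combination of these $w_J$. \hfill$\square$

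\medskip

\n {\it Proof of part} (iii) {\it of Theorem B.}

\smallskip

By (6), it is enough to show that the image of $a\mapsto a'$ is the free submodule with basis the admissible $w_J$ of degree $m$.

\smallskip

{\it The image is contained in that submodule, for every odd $p$.} The group $G_m$ has exponent $p$. Commuting elements $g_0,\dots,g_d$ thus define a homomorphism $({\bf Z}/p)^{d+1}\to G_m$, and hence, by (c), a top coefficient $\la a;g_0,\dots,g_d\ra$. It is multilinear on each abelian subgroup, and invariant under conjugation. If $\varepsilon$ is the standard generator of the center and $v_j$ is the image of $g_j$ in $V$, then
$$\la a;\varepsilon,g_1,\dots,g_d\ra=\la a';v_1,\dots,v_d\ra.$$
Let $d<m$. There are elements $g,g'$ which commute with $g_1,\dots,g_d$ and satisfy $g'gg'^{-1}=\varepsilon g$. Conjugation by $g'$ gives $\la a;\varepsilon g,g_1,\dots,g_d\ra=\la a;g,g_1,\dots,g_d\ra$, so $\la a';v_1,\dots,v_d\ra=0$. By (ii) and Lemma 4, $a'$ involves only the $w_J$ with $|J|=m$.

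\smallskip

{\it Each of these $w_J$ is in the image.} Let $\Pi$ be the set of those $i$ with $\{2i-1,2i\}\subset J$, and let $\Pi'$ be the set of those $i$ for which this pair does not meet $J$. Since $|J|=m$, both sets have the same size $r\leqslant m/2$. In the exterior algebra $\bigwedge V\subset H^\bullet(V^*,\F_p)$, put
$$\lambda=\sum_{i\in\Pi}e_if_i,\qquad\mu=\sum_{i\in\Pi'}e_if_i,\qquad\theta=s\sum_{j=0}^r\lambda^j(-\mu)^{r-j},$$
where $s$ is the product of the $m-2r$ basis vectors selected by $J$ in the other pairs. We have $\omega s=(\lambda+\mu)s$, so that
$$\omega\theta=s\,(\lambda^{r+1}-(-\mu)^{r+1})=0,\qquad\theta\equiv(r+1)\lambda^rs\pmod\omega.$$
The second formula shows that $\theta$ defines the invariant $\pm(r+1)!\,w_J$.

Represent $\omega$ and $\theta$ by cocycles on $V^*$, and choose a cochain $\eta$ on $V^*$ with $d\eta=\omega\cup\theta$. Let $c:G_m\to\F_p$ be the central coordinate, so that $c(\varepsilon g)=c(g)+1$ and $dc=-\omega$. Then $c\cup\theta+\eta$ is a cocycle of degree $m+1$ on $G_m$, and it defines an invariant $a$. Twisting a homomorphism ${\rm Gal}(K_s/K)\to G_m$ by a character $\chi$ with values in the center adds $\chi\cup\theta$ to the pull-back of this cocycle. Hence $a'=\pm(r+1)!\,w_J$, and $(r+1)!$ is invertible mod $p$ since $p>1+m/2$. \hfill$\square$

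\medskip

\n {\it What is not proved.}

\smallskip

The method says nothing about the surjectivity of the norm residue map, and it does not decide whether the extension in Theorem A is needed. For $p=2$, the scalar products determine an invariant, but we do not give a basis; Lemma 4 uses that $p$ is odd. For odd $p\leqslant1+m/2$, we know only that $\Inv(G_m)/I_m$ embeds in the free module with basis the admissible $w_J$ of degree $m$.

\bigskip
\begin{center} References \end{center}

\n [BB] F. Bogomolov and C. B\"ohning, {\it Essential dimension, stable cohomological dimension, and stable cohomology of finite Heisenberg groups}, arXiv:1405.1394.

\n [BBP] F. Bogomolov, C. B\"ohning and A. Pirutka, {\it On stable cohomology of central extensions of elementary abelian groups}, arXiv:1809.11023.

\n [Bl] R. Blok, {\it The generating rank of the symplectic grassmannians: hyperbolic and isotropic geometry}, European J. Combin. 28 (2007).

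\n [BRV] P. Brosnan, Z. Reichstein and A. Vistoli, {\it Essential dimension, spinor groups, and quadratic forms}, Ann. of Math. 171 (2010).

\n [C] A. Chapman, {\it Chain equivalences for symplectic bases, quadratic forms and tensor products of quaternion algebras}, arXiv:1312.1676.

\n [De] M. Demazure, {\it Invariants sym\'etriques entiers des groupes de Weyl et torsion}, Invent. Math. 21 (1973).

\n [Di] L. E. Dickson, {\it A fundamental system of invariants of the general modular linear group with a solution of the form problem}, Trans. AMS 12 (1911).

\n [HW] C. Haesemeyer and C. Weibel, {\it Norm varieties and the chain lemma (after Markus Rost)}, Abel Symp. 4, Springer, 2009.

\n [KM] N. Karpenko and A. Merkurjev, {\it Essential dimension of finite $p$-groups}, Invent. Math. 172 (2008).

\n [KP] V. Kac and D. Peterson, {\it Generalized invariants of groups generated by reflections}, Progr. Math. 60, Birkh\"auser, 1985.

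\n [MS] A. Merkurjev and A. Suslin, {\it $K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR 46 (1982).

\n [S1] J-P. Serre, {\it Cohomological invariants, Witt invariants, and trace forms}, ULS 28, AMS, 2003.

\n [S2] J-P. Serre, {\it Cohomological invariants mod 2 of Weyl groups}, arXiv, May 2018.

\n [Si] A. Sivatski, {\it The chain lemma for biquaternion algebras}, J. Algebra 350 (2012).

\n [TY] M. Tezuka and N. Yagita, {\it The image of the map from group cohomology to Galois cohomology}, Trans. AMS 363 (2011).

\bigskip

\n {\it Note.} The idea of parametrizing chains of norm moves by a tower of projective bundles, and of producing a point from a degree computation mod $p$, is due to Rost, who used it for a single symbol, cf. [HW]. Chain lemmas for products of quaternion algebras are studied in [Si] and [C]. The operators $\partial_v$ are those of [De]; for groups generated by pseudo-reflections in characteristic $p$, see [KP]. The points added here are Lemma 1, and the observation that the Chern classes of a family of maximal subfields of a matrix algebra are numerically trivial.

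The stable cohomology of $G_1$ is treated in [TY] and [BB]. For general $m$, [BBP] studies the subalgebra generated by the classes of degree $1$, and shows that its ideal of relations is generated by $\omega$ for large $p$, but not in general. Lemma 4 is a form of the computation of the generating rank of symplectic Grassmannians in odd characteristic, cf. [Bl]; the proof is included because it gives the basis.

\end{document}
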